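\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{theoremalph}{Theorem}
\newtheorem{corollaryalph}{Corollary}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\renewcommand{\thecorollaryalph}{\Alph{corollaryalph}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}

\begin{document}

\title{SRB measures as limits of round-off noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A computer iterates a map on a grid of mesh $1/N$. Its errors are deterministic, and every computed orbit is eventually periodic. We prove that these errors nevertheless select the SRB measure, for almost every $C^r$ map of the torus, $2\le r\le\infty$, in the sense of prevalence. Near a hyperbolic attractor, every computed orbit which runs for $\exp\sqrt{\log N}$ steps without repeating is distributed according to the SRB measure until it repeats, and most orbits do run that long. For expanding maps the final cycle is also distributed according to the SRB measure, for all but $N^{o(1)}$ initial points and along a set of precisions of density one that contains the powers of two. The main tool is an entropy inequality for computed orbits near attractors with a dominated splitting.
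\end{abstract}

\maketitle

\section{Introduction and main results}\label{se1}

The purpose of this paper is to obtain SRB measures as zero noise limits when the noise is the round-off of a computer.

An idea attributed to Kolmogorov is that the relevant invariant measures of a system are those which survive the addition of a small noise. For independent random noise on a hyperbolic attractor, the surviving measure is the SRB measure \cite{Ki,Yo}. The same idea has been used to construct SRB measures in the presence of a dominated splitting by Cowieson and Young \cite{CY}, by Mi \cite{Mi}, and by Cao, Mi and Yang \cite{CMY}. One of its main motivations, stressed by Eckmann and Ruelle \cite{ER}, is to explain numerical experiments, in which round-off is supposed to play the part of the noise.

The theory of random perturbations does not apply to round-off. The error is a function of the current point, so it is neither independent nor absolutely continuous. The conclusion can also fail: in binary arithmetic every orbit of $x\mapsto 2x$ ends at $0$. Whether round-off selects the SRB measure of a \emph{typical} map is an old question, discussed by G\'ora and Boyarsky \cite{GB} and by Lanford \cite{La}. As far as we know it has remained open even for expanding maps of the circle.

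Let $M=\RR^d/\ZZ^d$ and $M_N=(N^{-1}\ZZ/\ZZ)^d$. Let $R_N:M\to M_N$ round each coordinate to the nearest grid value, ties being rounded up. The \emph{discretization} of $f:M\to M$ is
$$f_N=R_N\circ f:M_N\to M_N.$$
A \emph{computed segment} of length $L$ is a sequence $x_0,\dots,x_{L-1}$ with $x_{j+1}=f_N(x_j)$. It is \emph{simple} if its terms are distinct, and its \emph{empirical measure} is $\frac1L\sum_j\delta_{x_j}$. We write $O_N(x)=\{f_N^j(x):j\ge0\}$, and we fix a distance for the weak$^*$ topology. Throughout the paper,
\begin{equation}\label{scales}
\ell=\log\log N,\qquad T=\big\lceil \exp\sqrt{\log N}\,\big\rceil,\qquad \zeta=N^{-1/\ell^3}.
\end{equation}
Thus $T$ and $1/\zeta$ tend to infinity more slowly than any power of $N$.

Fix $2\le r\le\infty$. The words \emph{almost every} $f\in C^r(M,M)$ are understood in the sense of prevalence \cite{HSY}. More precisely, in \S\ref{se31} we define one explicit random $C^\infty$ function $\xi:M\to\RR^d$, and each statement holds almost surely for $f_*+\xi$, whatever the map $f_*\in C^r(M,M)$.

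By an \emph{attractor} of a diffeomorphism $f$, with \emph{trapping region} $U$, we mean a set $\Lambda=\bigcap_{n\ge0}f^n(U)$, where $U$ is open and $f(\overline U)\subset U$. We also regard an expanding map as having the attractor $\Lambda=U=M$, with splitting $E=TM$, $F=0$. A \emph{hyperbolic attractor} is a transitive uniformly hyperbolic attractor other than a periodic sink; expanding maps are included.

\begin{theoremalph}\label{thA}
For almost every $f\in C^r(M,M)$ the following holds. Let $\Lambda$ be a hyperbolic attractor of $f$, with trapping region $U$ and SRB measure $\mu$, and let $\delta>0$. Then for all large $N$:
\begin{enumerate}
\item every simple computed segment in $U$ of length at least $T$ has its empirical measure within $\delta$ of $\mu$;
\item $\#O_N(x)\ge T$ for all but $\zeta N^d$ points $x\in M_N\cap U$.
\end{enumerate}
\end{theoremalph}

The first item holds for every initial point and has no upper bound on the length. Its analogue for true orbits is false. The two items together describe the set of all points that a computation ever visits.

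\begin{corollaryalph}\label{coA}In the setting of Theorem \ref{thA}, for Lebesgue almost every $x\in U$, the uniform measure on the whole computed orbit $O_{N}(R_{N}x)$ converges to $\mu$ as $N=2^n\to\infty$.
\end{corollaryalph}

Time averages over an infinite time see only the final cycle. By Theorem \ref{thA} they are correct unless this cycle is shorter than $T$. For expanding maps we show that such cycles attract almost nothing.

\begin{theoremalph}\label{thB}
For almost every $C^r$ expanding map $f$ of $M$, with absolutely continuous invariant probability $\mu$, there are a set $\cN\subset\mathbb N$ of density one containing the powers of $2$, and sets $B_N\subset M_N$ with $\#B_N\le N^{o(1)}$, such that
$$
\sup_{x\in M_N\setminus B_N}\ \sup_{L\ge T}\ \operatorname{dist}\Big(\frac1L\sum_{j=0}^{L-1}\delta_{f_N^j(x)},\ \mu\Big)\longrightarrow0\qquad(N\to\infty,\ N\in\cN).
$$
In particular, for Lebesgue almost every $x$,
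$$\lim_{n\to\infty}\ \lim_{L\to\infty}\ \frac1L\sum_{j=0}^{L-1}\delta_{f_{2^n}^j(R_{2^n}x)}=\mu .$$
\end{theoremalph}

Both theorems rest on a result which needs no hyperbolicity transverse to the expanding direction.

\begin{Definition}\label{stall}
A computed segment \emph{stalls} if, for some integer $S\ge\log N$, at least $S^{\ell^4}$ consecutive terms lie in a union of $S$ balls of radius $\zeta$. A \emph{round-off limit} in $U$ is a limit, along a sequence $N\to\infty$, of empirical measures of computed segments in $U$ which have length at least $T$ and do not stall.
\end{Definition}

\begin{theoremalph}\label{thC}
For almost every $f\in C^r(M,M)$ the following holds. Let $\Lambda$ be an attractor of $f$ whose periodic orbits are hyperbolic, with a dominated splitting $T_\Lambda M=E\oplus F$ in which $E\ne0$ is the stronger bundle and is uniformly expanded. Then every round-off limit $\mu$ in a trapping region of $\Lambda$ satisfies
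\begin{equation}\label{gibbs}
h_\mu(f)\ge\int\log|\det Df|_E|\,{\rm d}\mu .
\end{equation}
If the Lyapunov exponents along $F$ are nonpositive $\mu$-almost everywhere, then $\mu$ is an SRB measure.
\end{theoremalph}

The closest earlier result is that of G\'ora and Boyarsky \cite{GB}, for piecewise expanding interval maps. They obtain the absolutely continuous measure under the hypothesis that computed orbits fill a fixed proportion of the grid. Experiments and the analogy with random mappings indicate that the true length is about the square root of the number of available grid points \cite{GOY,La}. Flockermann \cite{Fl}, Guih\'eneuf \cite{Gu2}, and Guih\'eneuf and Monge \cite{GM} describe discretizations of generic expanding maps over a fixed number of steps as $N\to\infty$. For infinite time and Baire category the answer is negative: for a $C^1$-generic conservative diffeomorphism and a generic point, the measures on the final cycles accumulate on all invariant measures \cite{Gu}.

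In contrast with \cite{CY,Mi,CMY}, we have no stationary measure to work with, because the map is chosen once and then iterated. What remains of the noise is that the fine structure of a random map is unknown near a point which the orbit has not approached before. We show that after each such visit, with overwhelming probability, the orbit behaves correctly for about $\log N$ steps and then reaches another new point. The probability of several failures is small enough to be summed over the whole grid. For Theorem \ref{thB} we explore the basin of a short cycle backwards. It is close to a critical branching process, and it dies out.

Several ingredients are borrowed. The passage from volume estimates to \eqref{gibbs} follows \cite{Bow,CCE,CYZ}. Perturbing a map independently along an orbit is a standard method for prevalence \cite{KH}. The description of computed preimages by percolation on a tree appears, for a fixed number of steps, in \cite{Fl,Gu2}.

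Two questions are not settled here. For diffeomorphisms we do not exclude that a long computed orbit finally falls into a short cycle. Also, Theorem \ref{thB} concerns time averages, so it does not answer Lanford's question \cite{La} on the image of the uniform measure at one given time.

The paper is organized as follows. In \S\ref{se2} we recall the facts we need on SRB measures and prove two deterministic lemmas. The random perturbation is introduced in \S\ref{se3}, where we study one block of $O(\log N)$ steps. Long orbits are treated in \S\ref{se4}, and short cycles of expanding maps in \S\ref{se5}. The main results are proved in \S\ref{se6}.

\section{SRB measures and computed orbits}\label{se2}

An invariant probability is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and its conditional measures on unstable manifolds are absolutely continuous. We use two classical facts about $C^2$ maps.
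\begin{itemize}
\item On a hyperbolic attractor with unstable bundle $E$, the SRB measure is the only invariant probability satisfying \eqref{gibbs} \cite{Bow,Ru}. For an expanding map it is the absolutely continuous one.
\item For a diffeomorphism, $h_\mu(f)$ is at most the integral of the sum of the positive exponents. If there is a positive exponent almost everywhere, equality holds if and only if $\mu$ is an SRB measure \cite{LY}.
\end{itemize}

Computed orbits are $O(1/N)$-pseudo-orbits. For large $N$ they therefore remain in a trapping region of $\Lambda$, and they enter any smaller one after a bounded number of steps. Round-off limits are invariant and supported on $\Lambda$.

We always work in a small neighbourhood $\cU$ of a fixed map, and $N$ is always large. The letter $C$ and the symbols $O(\cdot)$ and $\asymp$ refer to constants which do not depend on $N$ or on the map in $\cU$. We let $A\ge2$ be a Lipschitz constant for all maps of $\cU$.

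The first lemma is the usual coding of orbits by a partition, written with a continuous weight.

\begin{Lemma}\label{coding}
Let $\mu$ be an invariant probability of a continuous map $f$ of $M$ with $h_\mu(f)<\infty$, and let $\rho,c>0$. There are a continuous function $\chi$ with $\int\chi\,{\rm d}\mu\le h_\mu(f)+c$, and $\gamma,C>0$, with the following property. For every $n$, the $\gamma$-pseudo-orbits $(y_1,\dots,y_n)$ can be divided into classes $\cC$ such that two members of a class are $\rho$-close at each time, and
$$\sum_{\cC}\ \sup_{y\in\cC}\ \exp\Big(-\sum_{i=1}^n\chi(y_i)\Big)\le C .$$
\end{Lemma}

\begin{proof}
Take a finite partition $\cP$ of diameter less than $\rho/2$ with $\mu$-null boundary. Put $\cP^p=\bigvee_{i=0}^{p-1}f^{-i}\cP$, with $p$ so large that $H_\mu(\cP^p)+1\le p(h_\mu(f)+c)$. Give $B\in\cP^p$ the weight $q(B)=\frac12(\mu(B)+1/\#\cP^p)$. These weights add up to $1$. The function $x\mapsto\max\{-\log q(B):x\in\overline B\}$ is upper semicontinuous, and its integral is at most $H_\mu(\cP^p)+\log2$. Choose a continuous function $p\chi$ above it, with integral at most $H_\mu(\cP^p)+1$.

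Take $\gamma$ so small that a $\gamma$-pseudo-orbit stays within $\rho/4$ of the true orbit of its first point for $p$ steps. Given a pseudo-orbit, choose $s\in\{1,\dots,p\}$ such that $p\sum_{i\equiv s}\chi(y_i)\le\sum_i\chi(y_i)$, the congruence being modulo $p$. Its class is determined by $s$, by the atoms of $\cP$ containing $y_1,\dots,y_{s-1}$, and by the atoms $B_i\in\cP^p$ containing $y_i$ for $i\equiv s$. On this class $\exp(-\sum\chi(y_i))\le\prod q(B_i)$. Hence the sum is at most $p(\#\cP)^p$.
\end{proof}

\begin{Lemma}\label{nostall}
Let $U$ be a trapping region of a hyperbolic attractor of $f_0$. For $f$ near $f_0$ and large $N$, no simple computed segment in $U$ stalls.
\end{Lemma}

\begin{proof}
By hyperbolicity there are $\rho_0>0$ and an integer $m\asymp\log N$ with the following property. If two computed orbits near the attractor are $\rho_0$-close at all times $|j|\le m$, then they are $C/N$-close at time $0$. Two computed orbits starting in the same ball of radius $\zeta$ stay $\rho_0$-close for $n$ steps, where $n\asymp\log N/\ell^3$.

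Consider consecutive terms of a simple segment lying in $S$ such balls, and discard the first and last $2m$ of them. A remaining term $x_j$ is determined, up to $C$ possibilities, by a choice of balls containing $x_{j-m},x_{j-m+n},\dots$ up to time $j+m$. Since the terms are distinct, their number is at most $4m+CS^{2m/n+1}\le 4m+CS^{C\ell^3}$. This is less than $S^{\ell^4}$ when $S\ge\log N$.
\end{proof}

\section{Random perturbations}\label{se3}

\subsection{The random map}\label{se31}
Fix a smooth $\beta\ge0$ supported in $(-1,1)^d$ with $\sum_{v\in\ZZ^d}\beta(x-v)=1$. For $k\ge2$ and $v\in(\ZZ/2^k\ZZ)^d$, let $\beta_{k,v}$ be the function on $M$ induced by $\beta(2^kx-v)$. Put
$$
\xi=\sum_{k\ge2}k^{-k}\sum_v\omega_{k,v}\,\beta_{k,v},
$$
where the \emph{parameters} $\omega_{k,v}$ are independent and uniformly distributed in $Q=[-1,1]^d$. The law of $\xi$ has compact support in $C^\infty(M,\RR^d)$. A property holds for almost every $f$ if the exceptions lie in a Borel set $\mathcal E$ with $\PP(f_*+\xi\in\mathcal E)=0$ for every $f_*$. Countably many such properties hold simultaneously for almost every $f$.

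Suppose we wish to prove a property for almost every $f$ in an open set $\cU$. If $f_*+\xi\in\cU$, then there is $k_0$ such that the map stays in $\cU$ when the parameters with $k\ge k_0$ are changed arbitrarily. We condition on the parameters with $k<k_0$ and take a countable union over $k_0$. So we may, and always will, assume that $f$ is a random map \emph{all of whose realizations lie in} $\cU$.

Each argument below uses the parameters of one \emph{level} $k=k(N)\to\infty$, and is conditional on all the other levels. We then write
$$\eta=2^{-k},\qquad a=k^{-k},$$
and denote by $g$ the map obtained by setting the parameters of level $k$ equal to zero. Thus $f-g$ is $O(a)$ in the $C^0$ norm and $O(a/\eta)$ in the $C^1$ norm. The value $f(x)$ depends only on the parameters whose bump is nonzero at $x$. We call them the \emph{parameters at} $x$. One of these bumps is at least $2^{-d}$ at $x$. Points more than $2\eta$ apart in the maximum norm have no parameter in common.

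We often reveal parameters one after another, choosing each in terms of those already seen. The unrevealed parameters then remain independent and uniform.

\subsection{Dominated splittings under the perturbation}\label{se32}
In the rest of \S\ref{se3} and in \S\ref{se4}, $f_0$ has an attractor $\Lambda$ as in Theorem \ref{thC}, with trapping region $U$, and $u=\dim E$. We use a metric adapted to the splitting. Extend $E$ continuously to a neighbourhood of $\Lambda$, and extend $\psi=\log|\det Df_0|_E|$ continuously to $M$. Fix $\lambda>1$ smaller than the least expansion along $E$.

Let $0<\varepsilon<\frac1{20}\log\lambda$. On a small trapping region choose a narrow cone field around $E$ such that the following holds for every linear map close enough to $Df_0(y)$. It maps the cone strictly into the next cone, it expands the vectors of the cone by at least $\lambda$, and its Jacobian on any $u$-plane of the cone is within a factor $e^{\varepsilon}$ of $e^{\psi(y)}$. Let $V$ be a smaller trapping region. Choose $\rho_0\gg\rho>0$ so small that the $\rho_0$-neighbourhood of $V$ lies well inside the domain of the cones, and $\psi$ varies by less than $\varepsilon$ on balls of radius $\rho_0$. Finally, take a small neighbourhood $\cU$ of $f_0$.

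We use the level and the block length
\begin{equation}\label{level}
k=\lfloor\log N/\ell^2\rfloor,\qquad m=\lfloor\log N/(2\log A)\rfloor .
\end{equation}
Then $\log(1/a)=o(m)$ and $\log T=o(k)$, and every fixed positive power of $\eta$ is $o(\zeta)$. During $m$ steps a computed orbit stays within $CN^{-1/2}$ of the true $f$-orbit of its first point.

Let $p_0$ be a large constant, fixed in the next proof. Let $P$ be the set of periodic points of $g$ in $U$ with period at most $p_0$. The periodic orbits of $f_0$ are hyperbolic. So, after shrinking $\cU$, the cardinality of $P$ is bounded, and $d(g^jx,x)\ge d(x,P)/C$ for $x\in V$ and $1\le j\le p_0$. (If $P$ is empty, put $d(x,P)=1$.) Hence there is a constant $C_1$ with the following properties.
\begin{itemize}
\item Points more than $C_1\eta$ apart have no parameter in common.
\item If $x\in V$ and $d(x,P)>C_1\eta$, then an $O(a)$-pseudo-orbit of $g$ starting at $x$ avoids, at times $1,\dots,p_0$, the supports of the bumps at $x$.
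\end{itemize}

Fix $x\in M_N\cap V$ with $d(x,P)>C_1\eta$, and a bump $\beta_*$ of level $k$ with $\beta_*(x)\ge2^{-d}$. Freeze all parameters except that of $\beta_*$, which we call $t$. The random map is then $f^{(t)}=f^{(0)}+a\beta_*t$.

We slice $Q$ by affine planes $\Pi$ parallel to $E(f^{(0)}x)$. To avoid boundary effects we enlarge the slices. Take a smooth $\sigma:\RR^d\to\RR^d$, supported in $2Q$ and equal to the identity on $Q$. On $D=\{t\in\Pi:|t|\le\rho_0/a\}$ define
$$\Phi_1(t)=f^{(0)}(x)+a\beta_*(x)t,\qquad \Phi_{j+1}(t)=f^{(\sigma(t))}(\Phi_j(t)).$$
For $t\in Q$ this is the true orbit of $x$. Put
$$
\Psi_n(t)=\sum_{j=1}^n\psi(\Phi_jt),\qquad B_n(t,s)=\{t'\in D:\ d(\Phi_jt,\Phi_jt')\le s\ \text{ for }1\le j\le n\}.
$$

\begin{Lemma}\label{volume}
For $t\in\Pi\cap Q$, $n\ge1$ and $\rho/2\le s\le10\rho$,
$$C^{-1}a^{-u}e^{-\Psi_n(t)-2\varepsilon n}\le{\rm Leb}_\Pi\,B_n(t,s)\le Ca^{-u}e^{-\Psi_n(t)+2\varepsilon n}.$$
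\end{Lemma}

\begin{proof}
We have
$$D\Phi_{j+1}=Df^{(\sigma(t))}\,D\Phi_j+a\beta_*(\Phi_j)\,D\sigma .$$
The last term vanishes for $j\le p_0$, and it is always $O(a)$. Suppose inductively that $D\Phi_j$ maps the direction of $\Pi$ into the cone and expands it by at least $a\lambda^{j-1}/C$. Then $D\Phi_{j+1}=L_jD\Phi_j$ on this direction, where $L_j$ is a linear map within $C\lambda^{-p_0}$ of $Df^{(\sigma(t))}$. Here $C$ does not depend on $p_0$, and we fix $p_0$ so large that $L_j$ has the cone properties above. The induction continues.

Thus every $\Phi_j$ is an immersion tangent to the cones, and each step expands the induced metric by at least $\lambda$. The disc $\Phi_1(D)$ has radius much larger than $\rho$. A small intrinsic ball tangent to the cones is a graph, so its intrinsic and ambient distances are comparable. By induction on $n$, $\Phi_n$ maps $B_n(t,s)$ injectively onto a set which contains, and is contained in, intrinsic balls of radius comparable to $\rho$. On $B_n(t,s)$ the Jacobian of $\Phi_n$ is within a factor $Ce^{2\varepsilon n}$ of $a^ue^{\Psi_n(t)}$.
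\end{proof}

\subsection{One block}\label{se33}
We keep $x$ as above and write $x_j=f_N^j(x)$. In the next two lemmas the probability refers to $t$ alone, and the bounds are uniform in the frozen parameters. The first lemma says that the orbit reaches a new place.

\begin{Lemma}\label{escape}
There is $c_1>0$ such that the following holds for every fixed set $H$ of at most $T^2$ points. With probability at least $1-N^{-c_1}$, there is $n\in[m/2,m]$ with
$$d\big(x_n,\ H\cup P\cup\{x_0,\dots,x_{n-1}\}\big)>C_1\eta .$$
\end{Lemma}

\begin{proof}
Put $m'=\lceil m/2\rceil$ and $q=\lfloor k/(2\log_2A)\rfloor$, so that $A^q\le\eta^{-1/2}$. Suppose the conclusion fails for $t$. Cut $[m',m]$ into intervals of length at most $q$, at most $m/q+1$ in number. For the first time $j$ of each interval, record a point of $H\cup P$, or an earlier time, whose position is within $C_1\eta$ of $x_j$. The number of possible records is at most
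$$(CT^2)^{m/q+1}=\exp O\big(\ell^2\sqrt{\log N}\big)=e^{o(m)} .$$

On each interval the orbit follows, within $C\sqrt\eta$, either the $g$-orbit of the recorded point or its own course after the recorded time. Follow these references backwards, at most $m$ times. We find that each $x_j$ with $m'\le j\le m$ is within $Cm\sqrt\eta=o(1)$ of a point independent of $t$, or of some $x_i$ with $i<m'$. The point, or the index $i$, is determined by $j$ and the record.

Fix a slice $\Pi$. Choose a maximal family $(t_i)$ in $\Pi\cap Q$ with $t_{i'}\notin B_{m'}(t_i,\rho)$ for $i'\ne i$. The sets $B_{m'}(t_i,\rho/2)$ are disjoint, and ${\rm Leb}_\Pi D\le Ca^{-u}$. So Lemma \ref{volume} gives
$$\sum_ie^{-\Psi_{m'}(t_i)}\le Ce^{2\varepsilon m'} .$$
Two failing parameters in $B_{m'}(t_i,\rho)$ with the same record have $3\rho$-close orbits up to time $m$. Since $\psi\ge\log\lambda-\varepsilon$ on $V$, the set of these parameters has measure at most $Ca^{-u}e^{-\Psi_{m'}(t_i)}\lambda^{-(m-m')}e^{3\varepsilon m}$. Summing over $i$ and the records, we bound the measure of the failing parameters in $\Pi$ by $e^{o(m)}e^{5\varepsilon m}\lambda^{-m/2}$. This is at most a negative power of $N$, and Fubini's theorem completes the proof.
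\end{proof}

\begin{Lemma}\label{deviation}
Let $c\ge3\varepsilon$, and let $\chi,\gamma$ be given by Lemma \ref{coding} for $f_0$, $\rho$, $c$ and some invariant probability. Assume that $\cU$ is so small that computed orbits are $\gamma$-pseudo-orbits of $f_0$. There is $c_2>0$ such that, with probability at least $1-N^{-c_2}$,
$$\sum_{j=1}^n(\psi-\chi)(x_j)\le2cn\qquad\text{for all }n\in[m/2,m].$$
\end{Lemma}

\begin{proof}
Fix $n$, a slice $\Pi$ and a class $\cC$. Consider the parameters of $\Pi\cap Q$ for which $(x_1,\dots,x_n)\in\cC$ and the inequality fails. They all lie in $B_n(t,2\rho)$, where $t$ is any one of them. By Lemma \ref{volume} their measure is at most
$$Ca^{-u}e^{(3\varepsilon-2c)n}\sup_{y\in\cC}\exp\Big(-\sum_j\chi(y_j)\Big).$$
The sum over $\cC$ and $n$ is at most $Cma^{-u}e^{-cm/2}$, which is at most a negative power of $N$.
\end{proof}

\section{Long computed orbits}\label{se4}

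We keep the setting of \S\ref{se32}. Given a computed orbit $(x_j)$ in $V$, call a time $j$ \emph{fresh} if
$$d\big(x_j,\ P\cup\{x_0,\dots,x_{j-1}\}\big)>C_1\eta .$$
We follow the orbit by revealing the parameters at $x_0,x_1,\dots$ in turn. On arrival at a fresh time, none of the parameters at the current point has been revealed. So the lemmas of \S\ref{se33} apply there, conditionally on the past.

\subsection{The entropy inequality}

\begin{Proposition}\label{separate}
Let $\mu$ be an $f_0$-invariant probability on $\Lambda$ with $h_\mu(f_0)<\int\psi\,{\rm d}\mu$. There are a neighbourhood $\cU$ of $f_0$ and a continuous function $\varphi$ with $\int\varphi\,{\rm d}\mu>0$ such that, for almost every $f\in\cU$, every round-off limit $\nu$ of $f$ in $U$ satisfies $\int\varphi\,{\rm d}\nu\le0$.
\end{Proposition}

\begin{proof}
Put $c=\frac15(\int\psi\,{\rm d}\mu-h_\mu(f_0))$, and make the choices of \S\ref{se32} with $\varepsilon\le c/3$. Take $\chi$ from Lemma \ref{coding} for $\mu,\rho,c$, and shrink $\cU$ as in Lemma \ref{deviation}. The function $\varphi=\psi-\chi-3c$ satisfies $\int\varphi\,{\rm d}\mu\ge c$.

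\smallskip\noindent\emph{Step 1: every orbit has boundedly many bad blocks before time $T$.}
Let $x_0\in M_N\cap V$. The first \emph{block} starts at the first fresh time. A block starting at $j$ ends at the first fresh time $j+n$ with $m/2\le n\le m$, or at $j+m$ if there is no such time. It is \emph{good} if this fresh time exists and
$$\sum_{i=1}^n\varphi(x_{j+i})\le-cn .$$
Otherwise it is \emph{bad}. The next block starts at the first fresh time which is not earlier than the end of the current one. In particular, a good block is followed immediately by another block.

Whether a block is good is known when the next one starts. By Lemmas \ref{escape} and \ref{deviation}, with $H$ the set of earlier points, a block starting before time $T$ is bad with conditional probability at most $N^{-c_3}$, for some $c_3>0$. The probability that at least $J$ of these blocks are bad is therefore at most $(TN^{-c_3})^J$. Fix a constant $J$ for which this is at most $N^{-d-2}$. We sum over $x_0$ and apply the Borel--Cantelli lemma. Almost surely, for all large $N$, every computed orbit in $V$ has fewer than $J$ bad blocks starting before time $T$.

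\smallskip\noindent\emph{Step 2: a positive average forces many bad blocks.}
Suppose that a round-off limit has $\int\varphi\,{\rm d}\nu>0$. Then for some $\delta>0$ and arbitrarily large $N$ there is a segment in $V$ which does not stall, has length at least $T/2$, and has $\varphi$-average at least $\delta$. Restart it at a time where the partial sum of $\varphi$ is smallest. At least $\delta T/(3\|\varphi\|_\infty)\ge\sqrt T$ terms remain, and
\begin{equation}\label{pliss}
\sum_{j=1}^n\varphi(x_j)\ge0\qquad\text{for all }n\le\sqrt T .
\end{equation}

We bound the duration of each part of this orbit before time $\sqrt T$. If consecutive good blocks fill $[j,j']$, then \eqref{pliss} gives $0\le\|\varphi\|_\infty j-c(j'-j)$, so $j'\le Cj$. A bad block lasts at most $m$ steps.

Suppose finally that no time in $(j,j']$ is fresh. Then each $x_i$ with $j<i\le j'$ is within $C_1\eta$ of $P$ or of an earlier point. Hence it is within $C_1T\eta\le\zeta$ of $P\cup\{x_0,\dots,x_j\}$. Since the segment does not stall, $j'-j\le(j+C\log N)^{\ell^4}$.

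It follows that the first block starts before time $(C\log N)^{\ell^4+1}$. Moreover, if a block starts at time $j$, then a bad block has occurred, and a further block has started, by time $(Cj+C\log N)^{\ell^4+1}$. Iterating $J$ times, we find $J$ bad blocks before time $\exp(\ell^{5(J+2)})$, which is less than $\sqrt T$. This contradicts Step 1.
\end{proof}

\subsection{Most orbits are long}

\begin{Proposition}\label{long}
For almost every $f$ near $f_0$ and all large $N$, at most $\zeta N^d$ points $x\in M_N\cap U$ satisfy $\#O_N(x)<T$.
\end{Proposition}

\begin{proof}
Let $\theta N^d$ be the number of such points in $V$, and put $J=\lceil\ell^3\rceil$. Choose $J$ independent uniform points of $M_N$. Follow their orbits for $T$ steps, one orbit after another. We now require a fresh point to be farther than $C_1\eta$ from the earlier orbits as well. Fewer than $T^2$ points are visited in all.

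Given the earlier orbits, the next initial point fails to be fresh with probability at most $CT^2\eta^d$. Suppose it is fresh and lies in $V$. By Lemma \ref{escape}, with probability at least $1-TN^{-c_1}$, each block starting before time $T$ ends at a fresh time. There is then a fresh time $j\ge T$. Since no time is fresh after a repetition, the orbit has at least $T$ points.

Hence $\EE\,\theta^J\le(CT^2\eta^d+TN^{-c_1})^J\le\eta^{J/2}$, and
$$\PP(\theta>\eta^{1/4})\le\eta^{J/4}\le N^{-2}.$$
Almost surely $\theta\le\eta^{1/4}$ for all large $N$. A bounded iterate of $f_N$ maps $M_N\cap U$ into $V$, and it is at most $C$-to-one because $f$ is a local diffeomorphism. Since $C\eta^{1/4}\le\zeta$, the proof is complete.
\end{proof}

\section{Short cycles of expanding maps}\label{se5}

In this section $\cU$ is a small $C^2$ neighbourhood of an expanding map, and $\lambda>1$ is a lower bound for the expansion in an adapted metric. Distances compared with $\eta$ are measured in the maximum norm. We prove the following result.

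\begin{Proposition}\label{basin}
There is $c_4>0$ such that, with probability at least $1-N^{-c_4/\ell}$, at most $N^{C/\ell}$ points of $M_N$ fall into cycles of $f_N$ of length less than $2T$.
\end{Proposition}

We first count the points with a short orbit. We then show that each of them has few computed preimages.

\subsection{Preimages on the grid}
For $g\in\cU$ write $J_n(y)=|\det Dg^n(y)|$. The following standard facts hold uniformly in $\cU$; see \cite{Ru}.
\begin{itemize}
\item There is an invariant density $h$, with $C^{-1}\le h\le C$ and $\sum_{gy=z}h(y)/J_1(y)=h(z)$. In particular $\sum_{g^ny=z}1/J_n(y)\le C$.
\item There is a Markov partition of small diameter, with a fixed number $b$ of elements. Cylinders of length $n$ have diameter at most $C\lambda^{-n}$, and the sum of $\sup 1/J_n$ over them is at most $C$.
\item Every forward $\delta$-pseudo-orbit is $C\delta$-shadowed by a true orbit.
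\end{itemize}
Let $X$ be a set of diameter at most $A^{-n}/C$, with $C$ large enough. Then $X$ is contained in the image of one inverse branch of $g^n$. So it meets at most $b$ cylinders of length $n$, and
\begin{equation}\label{thin}
\sum_{y\in X,\ g^jy=z}\frac1{J_j(y)}\le C\lambda^{-n}\qquad\text{for all }z\text{ and }j\ge n .
\end{equation}

We now use levels for which $K=aN$ is large and at most $N^{1/3}$. For these levels $k\asymp\log N/\ell$ and $a/\eta\le1/K$. Consecutive amplitudes differ by a factor $O(\log N)$, so $K$ can be prescribed up to such a factor. As before, $g$ is the map with the chosen level removed.

\begin{Lemma}\label{onestep}
Let $q\in M$ and $y\in M_N$ satisfy $d(gq,y)=O(a)$. The grid points $x$ near $q$ with $f_N(x)=y$ lie within $O(a)$ of $q$. Their expected number is $(1+O(1/K))/J_1(q)$.
\end{Lemma}

\begin{proof}
The first assertion is clear. Freeze all parameters except one, $t$, whose bump satisfies $\beta_*(q)\ge2^{-d}$. Then $f(x)=f^{(0)}(x)+a\beta_*(x)t$ is uniformly distributed in a cube of side $2a\beta_*(x)$.

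Within $O(a)$ of $q$ we have $\beta_*(x)=(1+O(1/K))\beta_*(q)$. In the same region $f^{(0)}$ is within $O(a^2/\eta)=O(1/N)$ of an affine map with linear part $Dg(q)$. So there is a parallelepiped of volume $(2a\beta_*(q))^d/J_1(q)$ with the following properties. Away from an $O(1/N)$-neighbourhood of its boundary, the probability that $f_N(x)=y$ is $(2K\beta_*(x))^{-d}$ inside it and $0$ outside it. In that neighbourhood the probability is at most $(2K\beta_*(x))^{-d}$.

The parallelepiped contains $(1+O(1/K))(2K\beta_*(q))^d/J_1(q)$ grid points, and the neighbourhood of its boundary contains $O(K^{d-1})$. Summing over $x$ gives the result.
\end{proof}

\subsection{Counting short orbits}
Put $L=\lceil\exp((\log N)^{2/3})\rceil$ and $Z=\{x\in M_N:\#O_N(x)\le L\}$.

\begin{Lemma}\label{count}
$\EE\,\#Z\le\exp\big((\log N)^{3/4}\big)$.
\end{Lemma}

\begin{proof}
Use a level with $L\le K\le L^2$. In this proof
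$$n=\lfloor k/(2\log_2A)\rfloor,\qquad m=\lceil\log N/\log\lambda\rceil,$$
so that $n\asymp\log N/\ell$ and $m/n=O(\ell)$.

Let $x_0\in Z$, let $(x_j)$ be its computed orbit, and let $(w_j)$ be an itinerary of a $g$-orbit $(q_j)$ which $O(a)$-shadows it. Call $j$ a \emph{return} if $d(x_j,x_i)\le10\eta$ for some $i<j$. Every $j\ge L$ is a return. Consider the union of the integer intervals $[j,j+n)$ over all returns $j$. Its maximal intervals will be called \emph{copies}, and the times outside it \emph{free}.

Let $\tau\le L$ be the beginning of the first copy of length at least $m$, and suppose that this is the $R$-th copy. The \emph{type} of $x_0$ consists of $\tau$, the positions of the earlier copies, and the word $w_0\dots w_{\tau+m-1}$.

\smallskip\noindent\emph{The letters in a copy.}
Let $j$ be a return to the time $i<j$. Given $w_i,\dots,w_j$, the point $q_i$ is the image of $q_j$ under a known contraction. The condition $d(q_i,q_j)\le20\eta$ then confines $q_j$ to a set of diameter $O(\eta)$. So the earlier letters and the pair $(i,j)$ determine $w_j\dots w_{j+n-1}$ up to $C$ choices. The part of a copy which enters the type has length at most $m$, and is covered by at most $2m/n+2$ such windows. Given the earlier letters, there are thus at most $L^{C\ell}$ choices for its letters.

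\smallskip\noindent\emph{The expected number of points of one type.}
Fix a type, and now let $(q_j)$ be a fixed orbit in its cylinder. A computed orbit of this type satisfies $d(x_j,q_j)=O(a)$ for $j\le\tau$. Let $I$ consist of the free times before $\tau$ and the last $n-1$ times of each of the first $R-1$ copies. It is a union of $R$ intervals, it contains $0$, and it contains no return. So the points $x_j$, $j\in I$, have no parameter in common.

For prescribed values of $x_j$ and $x_{j+1}$, $j\in I$, the probability that all these transitions occur is therefore the product of their probabilities. We sum this product over the possible values, going backwards in each interval of $I$. There are $O(K^d)$ choices for the point following the interval, and Lemma \ref{onestep} bounds the sum at each earlier step. Since $(1+C/K)^L\le C$, the expected number of points of the type is at most
$$
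(CK^d)^R\prod_{j\in I}\frac1{J_1(q_j)}\le(CK^d)^R\lambda^{-n(R-1)}\prod_{j<\tau,\ j\text{ free}}\frac1{J_1(q_j)} .
$$

\smallskip\noindent\emph{The sum over types.}
There are at most $L^{2R}$ choices for the positions of the copies. The sum of the last product over the letters of one free interval contributes at most $C$. Each copy contributes at most $L^{C\ell}$. Hence
$$\EE\,\#Z\le\sum_{R\ge1}L^{C\ell R}\lambda^{-n(R-1)}\le2L^{C\ell},$$
because $\ell\log L=o(n)$. This is less than the stated bound.
\end{proof}

\subsection{Extinction of the tree of preimages}
Call $z\in M_N$ \emph{isolated} if it is not periodic for $f_N$ and $d(z,f_N^jz)>\zeta^2$ for all $j\ge1$.

\begin{Lemma}\label{extinct}
There is $c_5>0$ such that the following holds for every $z\in M_N$. Conditionally on $z$ being isolated and in $Z$, with probability at least $1-N^{-c_5/\ell}$, the set $\bigcup_{j\ge0}f_N^{-j}(z)$ has at most $N^{C/\ell}$ points.
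\end{Lemma}

\begin{proof}
Use a level with $N^{1/4}\le K\le N^{1/3}$. Reveal the parameters along $O=O_N(z)$, which decide the conditioning event. Put
$$n_2=\lfloor k/(4\log_2A)\rfloor,\qquad n_1=\lfloor\kappa n_2\rfloor,\qquad \Theta=\lfloor\lambda^{n_1/4}\rfloor,$$
where $0<\kappa<1/2$ is so small that $b^{n_1}\le\lambda^{n_2/2}$. Then $\log\Theta\asymp\log N/\ell$ and $\eta A^{2n_2}\le\sqrt\eta=o(\zeta^2)$.

\smallskip\noindent\emph{Step 1: the exploration.}
Consider the tree whose vertices of depth $j$ are the points $y\in g^{-j}(z)$, the parent of $y$ being $gy$. Each point of $f_N^{-j}(z)$ follows one branch of this tree within $O(a)$. Let $X(y)$ be the number of these points attached to $y$. They lie within $C/N$ of a single point of $f^{-j}(z)$, so $X(y)\le C_2$ for a constant $C_2$. Fix $s$ with $J_s\ge4C_2$ everywhere.

Initially the root is \emph{pending}. In one \emph{step} we take a pending vertex and reveal the parameters within $O(a)$ of its descendants of generations $1,\dots,s$. We say that these descendants are \emph{examined}. We then replace the vertex by its descendants of generation $s$ which have $X\ge1$. We stop just before a step, and declare a \emph{clash}, if a vertex to be examined is within $10\eta$ of $O$, or of another vertex examined in this step or earlier.

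Before a clash, each examination uses new parameters. We examine parents before children. By Lemma \ref{onestep},
\begin{equation}\label{mean}
\EE\big(X(y)\mid\text{past}\big)=(1+O(1/K))\,\frac{X(gy)}{J_1(y)} .
\end{equation}

\smallskip\noindent\emph{Step 2: clashes are rare.}
The first $\Theta$ steps involve depths at most $s\Theta\le K$. By \eqref{mean}, a given vertex $y$ of depth $j$ is called for examination in these steps with probability at most $C/J_j(y)$.

Now let $y$ and $y'$ lie $i$ and $i'$ generations below their last common ancestor $v$, which has depth $j$. Both are called with probability at most
$$\frac{C}{J_j(v)J_i(y)J_{i'}(y')} .$$
Indeed $X(v)\le C_2$, and below $v$ we apply \eqref{mean} to the product of the current values of $X$ on the two branches. Each examination changes only one factor of this product. There are three kinds of clash.

(a) \emph{A vertex of depth $j\ge1$ is within $10\eta$ of $O$.} If $j<n_2$, applying $g^j$ puts $z$ within $C\sqrt\eta$ of a point of $f_N(O)$. This is impossible, since $z$ is isolated. By \eqref{thin}, the depths $j\ge n_2$ contribute a probability at most $C\Theta L\lambda^{-n_2}$.

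(b) \emph{Two vertices $y,y'$ clash, with $i\le i'$ and $i'\ge n_1$.} Sum first over $y'$, using \eqref{thin} for the ball of radius $10\eta$ around $y$. Then sum over $y$, over $v$ and over the three depths. The probability is at most $C\Theta^3\lambda^{-n_1}$.

(c) \emph{Two vertices clash, with $i\le i'<n_1$.} Distinct points of $g^{-i}(v)$ are at least $A^{-i}/C$ apart, so $p=i'-i\ge1$. Applying $g^{i'}$ gives $d(g^pv,v)\le C\eta A^{n_1}$. If $v$ had depth less than $n_2$, we would get $d(g^pz,z)\le C\sqrt\eta$, again contradicting isolation. The points $v$ which satisfy the inequality for some $p<n_1$ are covered by $Cb^{n_1}$ sets of diameter $C\eta A^{n_1}$, one for each cylinder of length $p+1$. By \eqref{thin}, the probability is at most $C\Theta b^{n_1}\lambda^{-n_2}$.

Since $L=\Theta^{o(1)}$, the total probability of a clash in the first $\Theta$ steps is $O(\Theta^{-1/2})$.

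\smallskip\noindent\emph{Step 3: the process is critical.}
Let $W$ be the sum of $h(y)X(y)$ over the pending vertices. By the equation for $h$, its increment in one step is
$$\Delta W=\sum_{y}h(y)\Big(X(y)-\frac{X(gy)}{J_1(y)}\Big),$$
the sum being over the vertices examined in that step. By \eqref{mean} the terms are martingale differences up to $O(1/K)$. So $|\Delta W|\le C$ and $\EE(\Delta W\mid\text{past})=O(1/K)$.

Follow any one branch for $s$ generations below the vertex being treated. The value of $X$ at its end is an integer whose mean lies between $1/C$ and $1/2$. So its variance is bounded below, and hence so is the variance of one of the $s$ terms along the branch. The terms are orthogonal up to $O(1/K)$, and therefore $\EE((\Delta W)^2\mid\text{past})\ge1/C$.

Stop the exploration when $W=0$, when $W\ge\sqrt\Theta$, at a clash, or after $\Theta$ steps, whichever comes first. Let $\tau$ be the number of steps made. Since $\Theta\le K$, we have $\EE W_\tau\le C$. Thus
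$$\PP(W_\tau\ge\sqrt\Theta)\le C/\sqrt\Theta,\qquad \EE W_\tau^2\le C\sqrt\Theta .$$
Each step before $\tau$ raises the conditional expectation of $W^2$ by at least $1/C-O(\sqrt\Theta/K)$. So $\EE\tau\le C\sqrt\Theta$, and $\PP(\tau=\Theta)\le C/\sqrt\Theta$.

Together with Step 2, this shows that $W$ reaches $0$ within $\Theta$ steps with probability $1-O(\Theta^{-1/2})$. All computed preimages of $z$ have then been found, and there are at most $C\Theta$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basin}]
By Lemmas \ref{count} and \ref{extinct}, the expected number of isolated points of $Z$ with more than $N^{C/\ell}$ computed preimages is at most $\exp((\log N)^{3/4})N^{-c_5/\ell}$. So, outside an event of probability $N^{-c_4/\ell}$, there is no such point and $\#Z\le N^{1/\ell}$.

Let $x$ fall into a cycle of length less than $2T$. Suppose first that $O_N(x)$ contains no isolated point. Every point of this orbit outside the cycle is then within $\zeta^2$ of a later point. So the points which are at most $L/2$ steps from the cycle are within $L\zeta^2\le\zeta$ of it. By Lemma \ref{nostall}, with $S=2T$, there are fewer than $(2T)^{\ell^4}<L/4$ of them. Hence $\#O_N(x)<L$, and $x\in Z$.

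Otherwise let $z$ be the last isolated point on the orbit of $x$. The previous case applies to $f_N(z)$, so $z\in Z$. In both cases $x$ belongs to $Z$ or is a computed preimage of an isolated point of $Z$. There are at most $N^{C/\ell}$ such points.
\end{proof}

\section{Proof of the main results}\label{se6}

Any trapping region can be slightly enlarged to a trapping region of the same attractor which is a finite union of rational balls. So it is enough to treat one fixed open set $U$.

\subsection{Proof of Theorem \ref{thC}}
Consider the pairs $(f_0,\mu)$ such that $U$ is a trapping region of an attractor of $f_0$ as in the theorem, and $\mu$ is an invariant probability on it which violates \eqref{gibbs}. Proposition \ref{separate} gives each pair an open neighbourhood $\cU\times\{\nu:\int\varphi\,{\rm d}\nu>0\}$. Maps and measures form separable metrizable spaces, so countably many of these neighbourhoods cover all the pairs. Let $f$ lie outside the corresponding exceptional sets. If a round-off limit $\mu$ of $f$ violated \eqref{gibbs}, then $(f,\mu)$ would lie in one of these neighbourhoods, contradicting Proposition \ref{separate}.

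If the exponents along $F$ are nonpositive, the right side of \eqref{gibbs} is the integral of the sum of the positive exponents. So $\mu$ is an SRB measure, by the facts recalled in \S\ref{se2}. \qed

\subsection{Proof of Theorem \ref{thA} and Corollary \ref{coA}}
By Lemma \ref{nostall}, every limit of empirical measures of simple segments of length at least $T$ is a round-off limit. By Theorem \ref{thC} it satisfies \eqref{gibbs}, so it is the SRB measure. Item (1) follows by compactness. Item (2) follows from Proposition \ref{long}, applied to a countable family of neighbourhoods.

The whole orbit $O_N(x)$ is a simple segment. The cells of the exceptional grid points in item (2) have total Lebesgue measure at most $\zeta$, and $\zeta$ is summable along $N=2^n$. The Borel--Cantelli lemma gives the corollary. \qed

\subsection{Proof of Theorem \ref{thB}}
We work in one of countably many neighbourhoods $\cU$ as in \S\ref{se5}. Call $N$ \emph{regular} if the conclusion of Proposition \ref{basin} holds. The bound $N^{-c_4/\ell}$ is summable along $N=2^n$, so almost surely all large powers of $2$ are regular. The expected proportions of irregular integers in the intervals $[2^n,2^{n+1})$ are summable for the same reason. So almost surely these proportions tend to zero.

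Let $\cN$ consist of the regular integers and the powers of $2$. For regular $N$, let $B_N$ be the set of points falling into cycles of length less than $2T$; for the other $N$ let $B_N$ be empty. Then $\#B_N\le N^{C/\ell}=N^{o(1)}$.

Let $N$ be regular and $x\notin B_N$. Any $2T$ consecutive points of the orbit of $x$ are distinct. A segment of length at least $T$ can therefore be cut into simple segments with lengths between $T$ and $2T$. By Theorem \ref{thA}, their empirical measures converge uniformly to $\mu$, and so do their convex combinations. This proves the first assertion.

Finally, $\sum_n2^{-nd}\#B_{2^n}<\infty$. So Lebesgue almost every $x$ satisfies $R_{2^n}x\notin B_{2^n}$ for all large $n$, and the second assertion follows. \qed

\begin{thebibliography}{CMY}

\bibitem[Bow]{Bow} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

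\bibitem[CMY]{CMY} Y. Cao, Z. Mi and D. Yang, \emph{On the abundance of SRB measures}, arXiv:1804.03328.

\bibitem[CCE]{CCE} E. Catsigeras, M. Cerminara and H. Enrich, \emph{The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[CY]{CY} W. Cowieson and L.-S. Young, \emph{SRB measures as zero-noise limits}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang and J. Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. 375 (2020).

\bibitem[ER]{ER} J.-P. Eckmann and D. Ruelle, \emph{Ergodic theory of chaos and strange attractors}, Rev. Modern Phys. 57 (1985).

\bibitem[Fl]{Fl} P. P. Flockermann, \emph{Discretizations of expanding maps}, doctoral thesis, ETH Z\"urich, 2002.

\bibitem[GB]{GB} P. G\'ora and A. Boyarsky, \emph{Why computers like Lebesgue measure}, Comput. Math. Appl. 16 (1988).

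\bibitem[GOY]{GOY} C. Grebogi, E. Ott and J. A. Yorke, \emph{Roundoff-induced periodicity and the correlation dimension of chaotic attractors}, Phys. Rev. A 38 (1988).

\bibitem[Gu1]{Gu} P.-A. Guih\'eneuf, \emph{Physical measures of discretizations of generic diffeomorphisms}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem[Gu2]{Gu2} P.-A. Guih\'eneuf, \emph{Degree of recurrence of generic diffeomorphisms}, Discrete Analysis (2019).

\bibitem[GM]{GM} P.-A. Guih\'eneuf and M. Monge, \emph{Cram\'er distance and discretisations of circle expanding maps I: theory}, Nonlinearity 36 (2023).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[KH]{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

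\bibitem[Ki]{Ki} Y. Kifer, \emph{Random perturbations of dynamical systems}, Birkh\"auser, 1988.

\bibitem[La]{La} O. E. Lanford III, \emph{Informal remarks on the orbit structure of discrete approximations to chaotic maps}, Experiment. Math. 7 (1998).

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).

\bibitem[Mi]{Mi} Z. Mi, \emph{SRB measures for some diffeomorphisms with dominated splittings as zero noise limits}, arXiv preprint, 2018.

\bibitem[Ru]{Ru} D. Ruelle, \emph{The thermodynamic formalism for expanding maps}, Comm. Math. Phys. 125 (1989).

\bibitem[Yo]{Yo} L.-S. Young, \emph{Stochastic stability of hyperbolic attractors}, Ergodic Theory Dynam. Systems 6 (1986).

\end{thebibliography}

\end{document}
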